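\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\vfi}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}
\title[Profiles of gradient blow-up]{A critical exponent for the profiles of boundary gradient blow-up in the diffusive Hamilton-Jacobi equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dirichlet problem for
$$u_t-\Delta u=|\nabla u|^p,\qquad p>2,$$
in an arbitrary smooth bounded domain of dimension $n\ge2$. At a gradient blowup point, the leading term of $u_\nu^{2-p}$, if there is one, is a parabolically homogeneous polynomial $P$ which is nonnegative in the past. We prove that all such polynomials occur if and only if
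$$p<\frac{9+\sqrt{33}}4=3.686\ldots$$
For each even degree $m\ge4$ there is a sharp threshold of this kind. Above it, the existence of the profile is governed by the sign of
$$(\partial_t-\Delta)^{\frac1{2(p-1)}}P^{\frac{p-1}{p-2}}$$
on the zero set of $P$. As a consequence, every domain, including the ball, carries single-point singularities whose rates violate the quantization known in one dimension. Anomalous powers and logarithmic corrections also appear in the final tangential profile.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $p>2$ and let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain of class $C^\infty$. We are concerned with the problem
\be\label{VHJ}
u_t-\Delta u=|\nabla u|^p\ \hbox{ in }\Omega\times(0,T),\qquad u=0\ \hbox{ on }\partial\Omega\times(0,T),
\ee
which comes from stochastic control and from the KPZ model of surface growth. Classical solutions with large data undergo gradient blowup (GBU): they stay bounded, but their gradient becomes infinite on the boundary in finite time (see \cite{SZ} and the references therein).

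In one dimension, the list of singularities is known. Mizoguchi and Souplet \cite{MS} proved that the GBU rate is always $(T-t)^{-j/(p-2)}$ for a positive integer $j$, and that each $j$ occurs. In higher dimensions, the final profile in the normal direction is universal \cite{FPS}, and the rate with $j=1$ was obtained in \cite{AS} for $p\le3$ and a class of solutions increasing in time near the boundary.

Less is known along the boundary. Single-point GBU was constructed in some symmetric planar domains in \cite{LS,E}, and it is asked in \cite{E} whether it can occur elsewhere than at a local minimum of the curvature. For $n=2$, $p\le3$, a flat boundary and solutions monotone on each side of an isolated singularity, Porretta and Souplet \cite{PS1} found that $u_\nu(x,T)$ is of order $|x|^{-2/(p-2)}$. They asked whether the behavior changes for larger $p$, and the existence of other tangential profiles was suspected in \cite{FPS}. Behind these questions lies the problem of {\bf determining which singularities can form at a given point of a given domain.}

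\subsection{Main results: which profiles occur}
We set
$$\beta=\frac1{p-1},\qquad q=\frac{p-1}{p-2},\qquad d_p=\beta^\beta,\qquad c_p=qd_p .$$
Fix any $a\in\partial\Omega$, and parametrize $\partial\Omega$ near $a$ by the orthogonal projection $x\in\R^{n-1}$ onto the tangent plane. Let $\nu$ be the inward normal, and put
$$\tau=T-t,\qquad r=(|x|^2+\tau)^{1/2},\qquad \phi=\frac{u_\nu^{2-p}}{p-2}.$$
In the degree of a polynomial, $\tau$ counts twice. We write $g\sim g'$ if $g/g'\to1$.

\begin{defn}
A nonzero polynomial $P(x,\tau)$, homogeneous of degree $m\ge1$, is {\bf admissible} if $P\ge0$ for $\tau\ge0$. (Then $m$ is even and $P$ is even in $x$.) A classical solution of \eqref{VHJ} has the {\bf profile} $P$ if $u_\nu>0$ near $(a,T)$ and $\phi=P+o(r^m)$ as $r\to0$. We say that $P$ is {\bf realized} if it is the profile of a nonnegative classical solution whose gradient blows up only at $a$.
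\end{defn}

This is the natural class: at any GBU point, either $u$ has a profile or $\phi$ vanishes to infinite order (Proposition \ref{class}). Our main result is the following.

\begin{thm}\label{main}
Let $p_*=(9+\sqrt{33})/4$.

(i) If $2<p<p_*$, then every admissible polynomial $P$ is realized, with $\phi\sim P+r^{m+2}$.

(ii) If $p\ge p_*$ and $b>0$ is large, then the admissible polynomial $(x_1^2-b\tau)^2$ is not the profile of any solution.
\end{thm}

To describe what happens for larger $p$, we set
$$\kappa=\kappa_m=mq-\beta>m,\qquad p_m=\frac{m+5+\sqrt{m^2+2m+9}}4 .$$
Thus $\kappa_m\le m+2$ if and only if $p\ge p_m$, and $p_4=p_*$. Let $\cT_\theta g(x,\tau)=e^{\theta\Delta_x}[g(\cdot,\tau+\theta)](x)$. For $m\ge4$ and $p\ge p_m$, we define $F_P(x,\tau)$ by the expansion, as $\Lambda\to\infty$,
\be\label{defF}
\int_0^\Lambda\bigl(P^q-\cT_\theta P^q\bigr)\frac{d\theta}{\theta^{1+\beta/2}}
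=\sum_{j=0}^{m/2}e_j(x,\tau)\Lambda^{\frac\kappa2-j}+
\begin{cases}F_P+o(1),&p>p_m,\\ F_P\log\Lambda+O(1),&p=p_m,\end{cases}
\ee
which is justified in Section 4. The function $F_P$ is continuous and homogeneous of degree $\kappa$. For $p>p_m$ it is a positive multiple of $(\partial_t-\Delta_x)^{\beta/2}P^q$, taken as a finite part. Put $L=1$ if $p>p_m$, $L=\log r^{-2}$ if $p=p_m$, and $c_*=d_pc_p^{-q}2^{-\beta}/\Gamma(\beta/2)$.

\begin{thm}\label{rule}
Let $p>2$, let $P$ be admissible of degree $m$, and let $\mathcal Z=\{P=0,\ \tau\ge0,\ r=1\}$.

(i) If $\mathcal Z=\emptyset$, or if $m\ge4$ and $p<p_m$, then $P$ is realized, with $\phi\sim P+r^{m+2}$.

(ii) Let $m\ge4$ and $p\ge p_m$. If $P$ is the profile of a solution, then $F_P\ge0$ on $\mathcal Z$. If $F_P>0$ on $\mathcal Z$, then $P$ is realized, with $\phi\sim P+c_*LF_P$.

(iii) Let $P=\tau^i|x|^{2j}$ with $i,j\ge1$, and let $p\ge p_m$. If $i$ and $j$ are both odd, then $P$ is realized. Otherwise $P$ is not the profile of any solution.
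\end{thm}

In particular, for each even $m\ge4$, all admissible polynomials of degree $m$ occur if and only if $p<p_m$. Degenerate profiles also produce new rates.

\begin{thm}\label{rates}
There are nonnegative classical solutions of \eqref{VHJ}, blowing up only at $a$, with each of the following behaviors, where $C,C'>0$.

(i) For $p>p_*$, with $\kappa=4q-\beta\in(4,6)$,
$$\|\nabla u(t)\|_\infty\sim C\tau^{-\frac{\kappa}{2(p-2)}},\qquad u_\nu(x,T)\sim C'|x|^{-\frac\kappa{p-2}}.$$

(ii) For $p=p_*$,
$$\|\nabla u(t)\|_\infty\sim C\bigl(\tau^3|\log\tau|\bigr)^{-\frac1{p-2}},\qquad u_\nu(x,T)\sim C'\bigl(|x|^6|\log|x||\bigr)^{-\frac1{p-2}}.$$

(iii) For any $p>2$, any rational $\vartheta\in(0,1)$ and any sufficiently large integer $j$,
$$\|\nabla u(t)\|_\infty\sim C\tau^{-\frac{j+\vartheta}{p-2}}.$$
\end{thm}

\subsection{Discussion and remarks}\hskip 3mm

\smallskip
(a) For all the solutions constructed here, $\phi$ determines the full space-time profile. If $y$ is the distance to the boundary, then
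\be\label{full}
\nabla u=d_p\Bigl[y+\bigl(\phi(x,t)/c_p\bigr)^q\Bigr]^{-\beta}\bigl(\nu+o(1)\bigr)\quad\hbox{as }(x,y,t)\to(0,0,T),\ t\le T.
\ee

(b) The choice $P=\tau+|x|^2$ gives solutions with the profile of \cite{PS1}, for all $p>2$ and at any point of any domain. The choice $P=(\tau+|x|^2)^j$ gives every tangential exponent $2j/(p-2)$. This answers the questions from \cite{E,FPS} recalled above.

\smallskip
(c) The set of possible singularities does change for large $p$, although the change found here takes place at $p_*$ and not at $3$. Unlike in \cite{PS1,MS}, profiles need not be pure powers and rates need not be quantized. For instance, for $p=4$ the one-dimensional rates are $\tau^{-j/2}$, whereas the rate $\tau^{-17/12}$ occurs in the disk.

\smallskip
(d) For the semilinear heat equation, the analogous question is which forms in the Herrero-Vel\'azquez classification occur. See \cite{MZ} for a degenerate example.

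\smallskip
(e) We do not treat the borderline case $\min_{\mathcal Z}F_P=0$, nor degenerate polynomials of degree $2$ when $p\ge4$. We also do not decide whether $\phi$ can vanish to infinite order.

\subsection{Ideas of proof}
We linearize around an approximate singular steady state $V$ and adjust finitely many modes by a topological argument. This strategy is due to Herrero and Vel\'azquez \cite{HV}, and was applied to the one-dimensional problem in \cite{MS}. The linearized operator $\cL$ is of Bessel type and needs no boundary condition. We treat the whole boundary layer as a source term for $\cL$, which is of higher order in a suitable weighted norm. An iteration in the manner of \cite{C} then gives polynomial expansions of $u-V$.

The passage from these weighted estimates to $u_\nu$ relies on barriers. They are built from the translated steady states used in \cite{PS1} and from the convexity of the nonlinearity. The first nonpolynomial term is the potential created by the layer. We compute it with the extension kernel of the fractional heat operator \cite{CS,ST}.

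The construction takes place among viscosity solutions, which may lose the boundary condition. It changes one homogeneous term at a time, by perturbing a solution already obtained (compare \cite{NZ}). Only at the end do we show that the solution can be made classical.

Sections 2 and 3 contain the linear theory and the barriers. The expansions are derived in Section 4, the solutions are constructed in Section 5, and the sign of $F_P$ is computed in Section 6. Section 7 gives a heuristic explanation of the exponents $p_m$.

\section{Preliminary properties}

We shift time so that $T=0$. Let $\cP u=u_t-\Delta u-|\nabla u|^p$, which is concave in $u$, and let $V(y)=c_py^{1-\beta}$. If $y$ is smooth on $\overline\Omega$ and positive in $\Omega$, then for any constant $h\ge0$,
\be\label{PV}
-\cP[V(y+h)]=d_p(y+h)^{-1-\beta}(h\Delta y+e),\qquad e=y\Delta y+\beta\bigl(|\nabla y|^p-|\nabla y|^2\bigr).
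\ee
Look for $y$ as a series $\mathrm d+\sum_{j\ge2}y_j\mathrm d^j$ in the distance $\mathrm d$ to $\partial\Omega$. The coefficient of $\mathrm d^{j-1}$ in $e$ is $j(j-\beta)y_j$ plus terms determined earlier. By Borel's lemma we may thus fix $y$ so that $e$, and hence $\cP V$, is $O(y^\infty)$. From now on, $V=V(y)$ is regarded as a function on $\overline\Omega$.

We extend $x$ as a constant along the normals and use the coordinates $X=(x,y,t)$. We extend $r$ so that $r^2-\tau$ is a smooth function on $\overline\Omega$, equal to $|x|^2+y^2$ near $a$ and positive elsewhere. Throughout, $X_0=(x_0,0,t_0)$, with $t_0\le0$, is a boundary point close to the origin, $s>0$ is small, and
$$Q_s(X_0)=\{|x-x_0|<s,\ 0<y<s,\ t_0-s^2<t\le t_0\},\qquad \rho^2=|x-x_0|^2+y^2+t_0-t .$$
We write $Q_s=Q_s(0)$, and we call $\{x=x_0,\ t=t_0\}$ the {\it axis} of $X_0$.

Let $\cS$ be the set of generalized viscosity solutions \cite{BDL} of
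$$\cP u=f\ \hbox{ in }\Omega\times(t_1,0],\qquad u=0\ \hbox{ on }\partial\Omega,\qquad u(t_1)=u_0 .$$
Here $t_1<0$, $f$ is Lipschitz, $u_0\in C(\overline\Omega)\cap C^2(\Omega)$ vanishes on $\partial\Omega$, and $\cP u_0$ is bounded. The class $\cS$ contains $V$, as well as the classical solutions of \eqref{VHJ} taken from a positive time on. We call $u\in\cS$ {\it exact} if $f=0$ for $t$ near $0$.

We always write $w=u-V$. Then
\be\label{eqw}
\cL w=N(\nabla w)+f-\cP V,
\ee
where
$$\cL=\partial_t-\Delta-p|\nabla V|^{p-2}\nabla V\cdot\nabla,\qquad
N(\xi)=|\nabla V+\xi|^p-|\nabla V|^p-p|\nabla V|^{p-2}\nabla V\cdot\xi .$$
In coordinates,
$$\cL=\partial_t-\sum a_{ij}\partial_{ij}-\frac{1+\beta}y\partial_y-\sum b_i\partial_i ,$$
with smooth coefficients. On $\{y=0\}$ we have $a_{in}=\delta_{in}$ and $a_{ij}=\delta_{ij}+O(|x|^2)$. The model operator is
$$\cL_0=\partial_t-\Delta_x-\partial_y^2-\frac{1+\beta}y\partial_y .$$

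To each polynomial $\Phi(x,\tau)$ we associate, linearly, a smooth function $W_\Phi=\Phi+O(y^2)$ with $\cL W_\Phi=O(y^\infty)$ near $a$, and with $W_1=1$ there. Indeed, for $j\ge2$, the equation determines $j(j+\beta)$ times the coefficient of $y^j$ as a differential operator of parabolic order at most $j$ applied to $\Phi$, and Borel's lemma applies. In particular, $W_\Phi$ vanishes at a boundary point to the same order as $\Phi$. We cut off $W_\Phi$ away from $a$, keeping $\partial_yW_\Phi=0$ on $\partial\Omega$, so that $\cL W_\Phi$ is bounded.

Finally, we use parameters and weights
$$0<\sigma<\sigma_p:=\min\Bigl(1,\frac1{p-2}\Bigr),\qquad\gamma=(1-\beta)\sigma<\beta,\qquad\omega_\mu=r^\mu(r/y)^\gamma .$$
For $|\xi|\le Cy^{-\beta}$ we have $|D^2N(\xi)|\le Cy^{\beta-1}$. Hence, if $|\xi|,|\bar\xi|\le C\min(y^{-\beta},\eps/y)$, then
\be\label{N}
0\le N(\xi)\le C\eps^{1+\sigma}y^{-2-\gamma},\qquad|N(\xi)-N(\bar\xi)|\le C\eps^\sigma y^{-1-\gamma}|\xi-\bar\xi|.
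\ee
This also holds with $\sigma=1$.

We now state three propositions and prove them afterwards. The first one collects standard facts.

\begin{prop}\label{visc}
Let $u\in\cS$.

(i) $u$ is continuous up to $\partial\Omega$, nonnegative there, and $C^{2,1}$ inside. Two solutions with the same initial datum satisfy $|u-\bar u|\le\int\|f-\bar f\|_\infty dt$. Moreover
\be\label{bern}
|u_t|\le C,\qquad|\nabla u|\le Cy^{-\beta},
\ee
where $C$ depends on $u$ only through $u_0$ and a bound for $\|f\|_\infty+\int\|f_t\|_\infty dt$.

(ii) Let $z$ be $C^{2,1}$ in a cylinder and continuous on its closure, with $\cP z\ge f$. If $z\ge0$ on $\partial\Omega$ and $z\ge u$ on the rest of the parabolic boundary, then $z\ge u$.

(iii) Let $\bar u\in C^{2,1}$ satisfy \eqref{bern}, let $v=u-\bar u$, and let $B$ be the backward cylinder of radius $cy$ at a point $X$. Then, on the cylinder of half the radius,
\be\label{whit}
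y|\nabla v|+y^{3/2}[\nabla v]_{C^{1/2}}\le C\sup_B\bigl(|v|+y^2|f-\cP\bar u|\bigr).
\ee
\end{prop}

Below, constants may depend on the constant in \eqref{bern}.

\begin{prop}\label{lin}
(i) For functions which are $O(y^{-\gamma})$, the maximum principle for $\cL$ holds in cylinders with no condition on $\{y=0\}$. If $|g|\le y^{-2-\gamma}$, then $\cL v=g$ has a unique solution in this class with zero data on the rest of the parabolic boundary, and $|v|\le Cy^{-\gamma}$.

(ii) If the cylinder is $\Omega\times(-2\ell^2,0]$ and $|g|\le(r+\ell)^ky^{-2-\gamma}$, then $|v|\le C(r+\ell)^ky^{-\gamma}$, with $C$ independent of $\ell\in(0,1)$.
\end{prop}

\begin{prop}\label{exp}
Let $\mu>0$ be noninteger and let $r(X_0)+s$ be small. Assume that
$$|v|\le A(s/y)^\gamma,\qquad y^2|\cL v|\le A(\rho/s)^\mu(\rho/y)^\gamma\qquad\hbox{in }Q_s(X_0).$$
Then there is a unique polynomial $\Phi$ of degree less than $\mu$ such that
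$$|v-W_\Phi|\le CA(\rho/s)^\mu(\rho/y)^\gamma\qquad\hbox{in }Q_s(X_0).$$
Moreover $|\Phi|\le CA$ there.
\end{prop}

\begin{proof}[Proof of Proposition \ref{visc}]
Existence, continuity, the sign on $\partial\Omega$ and the strong comparison principle are in \cite{BDL}. Comparison gives the bounds for $u-\bar u$ and $u_t$. Interior regularity follows from the local Lipschitz estimate \cite[Section 3.2]{AT} and linear theory. At each time, $\Delta u+|\nabla u|^p$ is bounded. If the gradient bound failed, the doubling lemma of \cite{PQS} would give a nonconstant entire solution of $\Delta v+|\nabla v|^p=0$, contrary to \cite{L}.

By strong comparison, $u$ is in $\Omega$ the increasing limit of the classical solutions $u_j$ with nonlinearity $\min(|\xi|^p,j^{p-2}|\xi|^2)$; cf.\ \cite[Section 3]{PS2}. Since $u_j=0$ on $\partial\Omega$, we have $u_j\le z$, which gives (ii). Finally, (iii) is the rescaled interior estimate for a linear equation with drift $O(1/y)$.
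\end{proof}

\begin{proof}[Proof of Proposition \ref{lin}]
We have $\cL y^{-\gamma}=(\gamma(\beta-\gamma)+O(y))y^{-2-\gamma}$. The maximum principle follows by subtracting $\eps e^{Ct}y^{-\gamma'}$ with $\gamma<\gamma'<\beta$. Existence follows by solving in $\{y>\eps\}$, with the barrier $Ce^{Ct}y^{-\gamma}$. For (ii), let
$$z=e^{K(t+2\ell^2)/\ell^2}(r^2+\ell^2)^{k/2}y^{-\gamma}.$$
Then $\cL z/z\ge cy^{-2}-C(y\ell)^{-1}+(K-C)\ell^{-2}\ge\frac c2y^{-2}$ for $K$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exp}]
Let $\|v\|_s=\sup_{Q_s(X_0)}(y/s)^\gamma|v|$. By Proposition \ref{lin}, $v=v_1+v_2$ with $\cL v_1=0$ and $\|v_2\|_s\le C\|y^2\cL v\|_s$. Let $\zeta(x,t)$ be a cutoff at scale $s$, vanishing on the side and bottom of $Q_s(X_0)$, and let $S=y^2+cs^2\zeta^2$. Then
$$\cL S^{-\gamma/2}\ge\bigl(\gamma(\beta-\gamma)-Cc-Cs\bigr)S^{-1-\gamma/2}>0$$
for $c$ small. Hence $|v_1|\le C\|v_1\|_s$ in $Q_{s/2}(X_0)$.

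By compactness, after rescaling and normalization, $v_1$ is as close as we wish, in the norm $\|\cdot\|_{1/4}$, to a bounded solution of $\cL_0W=0$. Such solutions are smooth up to $y=0$ and even in $y$, with interior estimates. This is seen by cutting off and using the heat kernel of $\cL_0$, which is the product of a Gaussian and a Bessel kernel. The Taylor polynomial of $W$ of degree less than $\mu$ solves the same equation. It is thus determined by its trace, and is the limit of the corresponding rescaled $W_\Phi$. So, for a fixed small $\lambda$, there is $\Phi$ with
$$\|v-W_\Phi\|_{\lambda s}\le\tfrac12\lambda^\mu\|v\|_s+C\|y^2\cL v\|_s,\qquad\sup_{Q_s(X_0)}|\Phi|\le C\bigl(\|v\|_s+\|y^2\cL v\|_s\bigr).$$

We iterate at the scales $\lambda^js$. By induction, the remainders are bounded by $CA\lambda^{j\mu}$. The polynomials subtracted contribute at most $CAs^{-\mu}y^{\mu+1}\le A(\rho/s)^\mu$ to $y^2\cL v$, and their sum converges. Uniqueness is seen in the region $\{y\ge\rho/2\}$.
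\end{proof}

We shall often compare expansions at the origin in the region $\{y\ge r/2\}$, where $\omega_\mu\le Cr^\mu$ for every $\sigma$.

\section{Barriers and the boundary layer}

For $\vfi\in\R$, set $h=(\vfi_+/c_p)^q$ and $V_\vfi=V(y+h)-\vfi$. For $y>0$ we have
\be\label{Vphi}
-1\le\partial_\vfi V_\vfi<0,\qquad0\le V_\vfi-V+\vfi\le C\vfi_+^qy^{-\beta}.
\ee
For $u\in\cS$ we define
$$\phi(X_0)=\sup\{\vfi:\ u\le V_\vfi\hbox{ on the axis of $X_0$ for small }y\}.$$
If $u$ is classical at $X_0$ and $u_\nu>0$, this equals $u_\nu^{2-p}/(p-2)$, because $V=(V')^{2-p}/(p-2)$.

Our barriers are based on the function
$$\Psi_h=\tfrac12\bigl(V(y+h)-V(h)\bigr)+c_0s^{-1-\beta}\bigl(|x-x_0|^2+t_0-t\bigr),\qquad0\le h\le s.$$
Since $-V''=(V')^p$ and $\frac12>2^{-p}$, we can fix $c_0>0$ so that, for small $s$,
\be\label{Psi}
\cP\Psi_h\ge c_0(y+h)^{-1-\beta}\quad\hbox{in }Q_s(X_0).
\ee
In the next two lemmas, $u\in\cS$, $c_1$ is a small constant, $d\le c_1s$ and $\Sigma=Q_s(X_0)\cap\{y\le d\}$.

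\begin{lem}\label{rel}
Let $\bar u\in C(\overline\Sigma)\cap C^{2,1}(\Sigma)$ be nonnegative on $\{y=0\}$, and let $\eps\le c_1s^{1-\beta}$. Assume that
$$|\bar u|\le2V(d),\qquad u-\bar u\le\eps,\qquad|f|+|\cP\bar u|\le\eps s^{\beta-1}y^{-1-\beta}\qquad\hbox{in }\Sigma .$$
Let $\eta$ be the supremum of $(u-\bar u)_+$ on $\Sigma\cap\{y=d\}$. Then $u-\bar u\le\eta+C\eps(d/s)^{1-\beta}$ on the axis for $y\le d$.
\end{lem}

\begin{proof}
Let $\lambda=6\eps s^{\beta-1}/c_0\le1$ and $z=(1-\lambda)\bar u+\lambda\Psi_0+\eta+2\lambda V(d)$. By concavity and \eqref{Psi}, $\cP z\ge f$. Also $z\ge\bar u+\eta+\lambda\Psi_0$, and $\lambda\Psi_0\ge6\eps$ on the side and bottom of $\Sigma$. So $u\le z$ by Proposition \ref{visc}(ii). On the axis, $z\le\bar u+\eta+5\lambda V(d)$.
\end{proof}

\begin{lem}\label{key}
Let $\eta\le\eps\le c_1d^{1-\beta}$ and $\vfi_0\in\R$. Assume that $|w|\le\eps$ and $|f|+|\cP V|\le\eps s^{-2}$ in $\Sigma$, and that $|w+\vfi_0|\le\eta$ on $\Sigma\cap\{y=d\}$. Then, on the axis for $y\le d$,
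$$V_{\vfi_0+E}\le u\le V_{\vfi_0-E},\qquad E=\eta+C\eps(d/s)^{1-\beta}+C\eps^qd^{-\beta}.$$
In particular $|\phi(X_0)-\vfi_0|\le E$.
\end{lem}

\begin{proof}
Take $\lambda$ as above. For $c_1$ small, we have $|\vfi_0\pm E|\le4\eps$ and $\lambda V(d)\le\eps$. For $\vfi=\vfi_0\mp E$ and the corresponding $h$, let
$$z^\pm=V_\vfi\pm\lambda(\Psi_h-V_{\vfi_+})=V_\vfi\mp\tfrac\lambda2V_{\vfi_+}\pm6\eps s^{-2}\bigl(|x-x_0|^2+t_0-t\bigr).$$
By \eqref{PV}, $|\cP V_\vfi|\le Ch(y+h)^{-1-\beta}+|\cP V|$, so that $\lambda\cP\Psi_h\ge2|\cP V_\vfi|+|f|$. Concavity then gives
$$\cP z^+\ge(1-\lambda)\cP V_\vfi+\lambda\cP\Psi_h\ge f,\qquad\cP z^-\le(1+\lambda)\cP V_\vfi-\lambda\cP\Psi_h\le f.$$
By \eqref{Vphi} and the choice of $E$, we have $z^-\le u\le z^+$ on the side, on the bottom and on $\{y=d\}$. On $\{y=0\}$ we have $z^+\ge0$, and $z^-\le0$ if $\vfi_0+E>0$. Comparison gives the result in this case.

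If $\vfi=\vfi_0+E\le0$, we obtain the lower bound from $\cL w\ge-\eps s^{-2}$ and Proposition \ref{lin}(i), which give
$$w\ge-\vfi-6\eps s^{-2}\bigl(|x-x_0|^2+t_0-t-Cy^2\bigr)\quad\hbox{in }\Sigma .$$
Hence $u\ge V-\vfi=V_\vfi$ on the axis.
\end{proof}

From now on, $\alpha\in(1-\beta,1)$ is arbitrary.

\begin{lem}\label{step}
For each small $\lambda>0$ there is $c>0$ with the following property. Let $u\in\cS$ satisfy $|w|\le\eps$ and $|f|+|\cP V|\le c\eps s^{-2}$ in $Q_s(X_0)$, where $r(X_0)+s+\eps s^{\beta-1}\le c$. Then $\phi_0=\phi(X_0)$ satisfies $|\phi_0|\le2\eps$ and, with $C$ independent of $\lambda$,
\begin{align}
&V_{\phi_0+C\lambda\eps}\le u\le V_{\phi_0-C\lambda\eps}&&\hbox{in }Q_{\lambda s}(X_0),\label{trap}\\
&|w|\le C_\lambda\bigl(|\phi_0|+\eps(\rho/s)^\alpha\bigr)&&\hbox{in }Q_s(X_0).\label{decay}
\end{align}
\end{lem}

\begin{proof}
By \eqref{eqw}, \eqref{N}, \eqref{whit} and compactness, the rescaled function $w/\eps$ is close, locally in $\{y>0\}$, to a solution of $\cL_0W=0$ with $|W|\le1$. Let $\vfi_0=-\eps W(0)$ and $d=\lambda^{1+q}s$. Since $W$ is smooth, for $c$ small we have
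$$|w+\vfi_0|\le C\lambda\eps\quad\hbox{in }Q_{2\lambda s}(X_0)\cap\{y\ge d\}.$$
Apply Lemma \ref{key}, with radius $\lambda s$, at each point of $\{y=0\}$ adjacent to $Q_{\lambda s}(X_0)$, and use \eqref{Vphi} for $y\ge d$. This gives \eqref{trap} with $\vfi_0$ in place of $\phi_0$, and $|\phi_0-\vfi_0|\le C\lambda\eps$.

Thus $|w|\le|\phi_0|+\frac12\lambda^\alpha\eps$ in $Q_{\lambda s}(X_0)$. If $|\phi_0|\le\frac12\lambda^\alpha\eps$, the hypotheses hold for $(\lambda s,\lambda^\alpha\eps)$, because $\alpha>1-\beta$, and we repeat. Otherwise $|w|\le2|\phi_0|$ in $Q_{\lambda s}(X_0)$. This proves \eqref{decay}.
\end{proof}

\begin{cor}\label{cor}
Let $u\in\cS$ satisfy $|w|\le Ar^2$ and $|f|\le A$. Then, for $X_0$ near the origin, $|\phi_0|\le2r(X_0)^{3/2}$, and $|w|\le C(|\phi_0|+\rho^\alpha)$ in a cylinder of fixed radius at $X_0$.

Moreover, let $\eps>0$, $\eps\ge|\phi_0|$ and $s=\eps^{1/\alpha}$. If $\lambda$ is small and $\eps+r(X_0)\le c(\lambda,A)$, then \eqref{trap} holds and
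\be\label{read}
|w(x_0,\lambda s,t_0)+\phi_0|\le C\lambda\eps .
\ee
\end{cor}

\begin{proof}
For the first part, apply Lemma \ref{step} with any small radius $s'\ge r(X_0)$ and the bound $|w|\le(s')^{3/2}$. Consequently $|w|\le C\eps$ in $Q_s(X_0)$. Since $\eps s^{\beta-1}\to0$ and $\eps s^{-2}\to\infty$ as $\eps\to0$, the lemma applies again, and \eqref{read} follows from \eqref{Vphi}.
\end{proof}

\section{Proof of main results: expansions near a singularity}

\begin{lem}\label{first}
There is $\delta=\delta(p,\alpha)>0$ with the following property. Let $u$ be exact, with $|w|\le Cr^k$ for some real $k\ge\alpha$. Whenever $\mu=k+\sigma(k-1+\beta)$ is noninteger, there is a polynomial $\Phi=O(r^k)$, of degree less than $\mu$, such that
\be\label{R}
R:=w+W_\Phi=O(\omega_\mu).
\ee
If $\sigma\ge\sigma_p/2$ and $r=r(X_0)$, then on the axis of $X_0$,
\be\label{layer}
V_{\Phi(X_0)+Cr^{k+\delta}}\le u\le V_{\Phi(X_0)-Cr^{k+\delta}}\quad\hbox{for }y\le r^{1+2q\delta},
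\ee
and $R=O(r^{k+\delta})$ outside this layer.
\end{lem}

\begin{proof}
By \eqref{N} and \eqref{whit}, $y^2|\cL w|\le C\omega_\mu$, so Proposition \ref{exp} gives \eqref{R}. Apply Lemma \ref{key} with
$$s=r^{1+q\delta},\quad d=r^{1+2q\delta},\quad\eps=Cr^k,\quad\vfi_0=\Phi(X_0),\quad\eta=C\bigl(r^{k+q\delta}+r^{\mu-2q\delta\gamma}\bigr).$$
Since $k-1+\beta\ge\alpha-1+\beta>0$, we get $E\le Cr^{k+\delta}$ for $\delta$ small.
\end{proof}

\begin{prop}\label{class}
Let $a$ be a GBU point of a classical solution of \eqref{VHJ}. Then either $\phi=O(r^k)$ for all $k$, or $u$ has a profile $P$. In the latter case, if $P$ has degree $m$, then $|w|\le Cr^m$ and $P$ is the leading term of $\Phi$ in \eqref{R}.
\end{prop}

\begin{proof}
We use \cite[Theorems 1.1 and 1.4]{FPS}. The first states that solutions of $-\Delta v=|\nabla v|^p$ in a half-space, vanishing continuously on its boundary, are one-dimensional. The second gives $u_\nu\to+\infty$ at $(a,T)$, and $u_\nu\sim d_py^{-\beta}$ on the normal at $a$ at the blowup time. With \eqref{bern}, they show that $s^{\beta-1}u(sx,sy,s^2t)\to V(y)$ uniformly on bounded sets. Thus $\sup_{Q_s}|w|=o(s^{1-\beta})$, and Lemma \ref{step} gives $\phi(0)=0$ and $|w|\le Cr^\alpha$.

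Assume that $|w|\le Cr^k$, and apply Lemma \ref{first}. Then $\phi=\Phi+O(r^{k+\delta})$. If $\Phi=O(r^{k+\delta})$, we get $|w|\le Cr^{k+\delta}$ and repeat. Otherwise $\Phi$ has a leading term $P$ of degree $m<k+\delta$, and $|w|\le Cr^m$. Finally, $P$ is admissible because $\phi>0$.
\end{proof}

In the rest of this section, $u$ is exact and $|w|\le Cr^m$ with $m\ge2$. We use \eqref{R} with $k=m$. Note that
$$\mu\uparrow\bar\kappa_m:=\min(\kappa_m,\,2m-1+\beta)\quad\hbox{as }\sigma\uparrow\sigma_p,$$
and that $\bar\kappa_m=\kappa_m$ if $p\ge3$. The next lemma remains accurate where $\phi$ is much smaller than $r^m$.

\begin{lem}\label{trace}
Let $M>0$. With $r,\phi,\Phi$ evaluated at $X_0\to0$, we have, for $0<y\le r$,
\be\label{tr}
|\phi-\Phi+R(x_0,y,t_0)|\le C|\phi|^{1+\sigma}y^{-\gamma}+Cr^\mu(y/r)^\alpha+o(|\phi|+r^M).
\ee
In particular $\phi=\Phi+O(r^\mu)+o(|\phi|)$.
\end{lem}

\begin{proof}
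We may assume $M\ge m$. Lemma \ref{step} gives $|\phi|\le Cr^m$ and $|w|\le C(|\phi|+r^m(\rho/r)^\alpha)$ in $Q_{2r}(X_0)$. Since $\alpha\sigma>\gamma$, it follows that
$$y^{2+\gamma}|\cL R|\le C|\phi|^{1+\sigma}+Cr^{\mu+\gamma}(\rho/r)^{\alpha+\gamma}\quad\hbox{in }Q_r(X_0).$$
Split $\cL R$ accordingly. Apply Proposition \ref{lin}(i) to the first part, and Proposition \ref{exp} with exponent $\alpha$ to the rest. We obtain a constant $R_0$ such that, on the axis,
$$|R-R_0|\le C|\phi|^{1+\sigma}y^{-\gamma}+Cr^\mu(y/r)^\alpha .$$
Let $\eps=|\phi|+r^M$ and evaluate at $y=\lambda\eps^{1/\alpha}$. There the right-hand side and $W_\Phi-\Phi$ are $o(\eps)$. By \eqref{read}, $|R_0-\Phi+\phi|\le C\lambda\eps+o(\eps)$. Since $\lambda$ is arbitrary, \eqref{tr} follows. For the last assertion, take $y=r$.
\end{proof}

\begin{prop}\label{second}
Let $P$ be admissible of degree $m\ge4$, and let $p\ge p_m$. There are a function $Z$ and numbers $\sigma$ and $\mu'>\kappa$ with the following property. If $P$ is the leading term of the polynomial in \eqref{R}, then, for a polynomial $\Phi=P+O(r^{m+1})$ of degree at most $\kappa$,
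\begin{align}
w&=Z-W_\Phi+O(\omega_{\mu'}),\label{w2}\\
\phi&=\Phi+c_*LF_P+o\bigl(|\phi|+P+r^\kappa L\bigr).\label{phi2}
\end{align}
\end{prop}

\begin{proof}
Let $h=(P/c_p)^q$. Since $P\ge0$, we have $|\nabla_xP|^2\le Cr^{m-2}P$. Hence $h\in C^{2,1}$, with $r|\nabla h|+r^2(|D^2h|+|h_t|)\le Cr^{mq}$.

\smallskip
{\bf Step 1.} {\it The potential of the layer.} Let $c_2=d_p2^{-\beta}/\Gamma(\beta/2)$, so that
$$d_py^{-\beta}=c_2\int_0^\infty e^{-y^2/4\theta}\theta^{-1-\beta/2}d\theta .$$
Set $G(X,\theta)=0$ for $\theta\le\tau$, and otherwise
$$G(X,\theta)=c_2(\theta-\tau)^{-1-\beta/2}e^{-y^2/4(\theta-\tau)}\,e^{(\theta-\tau)\Delta_x}[h(\cdot,\theta)](x).$$
Then $\cL_0G=0$ for $y>0$, and $G(X,\theta)=\theta^{\kappa/2-1}G(X/\sqrt\theta,1)$, where the dilation is parabolic. The function $G(\cdot,1)$ is smooth near the origin and even in $x$ and in $y$. Let $G_{2j}$ be its homogeneous Taylor terms, which satisfy $\cL_0G_{2j}=0$. We define
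$$\mathcal E=\int_0^1\Bigl(G(X,\theta)-\sum_{2j\le m}\theta^{\kappa/2-j-1}G_{2j}(X)\Bigr)d\theta,\qquad Z_1=\mathcal E-d_phy^{-\beta}.$$

Rescale $X$ to a point $\hat X$ with $r(\hat X)=1$. Then $r^{-\kappa}Z_1(X)$ is given by the same formula at $\hat X$, with the integral taken over $(0,r^{-2})$. The integral over $(0,4)$, minus $d_phy^{-\beta}$, is continuous up to $y=0$, because $\cT_\theta h-h=O(\theta)$. For $\theta\ge4$, the integrand is
$$\theta^{(\kappa-m-2)/2-1}G_{m+2}(\hat X)+O(\theta^{-2}).$$
This justifies \eqref{defF}, and shows that
\be\label{Z1}
Z_1=r^\kappa L\,\bigl(Y(\hat X)+o(1)\bigr),
\ee
uniformly, where $Y$ is continuous up to $y=0$ and $Y=-c_*F_P$ there.

\smallskip
{\bf Step 2.} {\it The equation for $Z$.} Let $Z_0=V(y+h)-V(y)$, $Z=Z_0+Z_1$ and $\xi_0=\partial_yZ_0\,\nabla y$. We claim that
\be\label{DZ}
|Z|+y|\nabla Z|+y^2|D^2Z|\le C\omega_\mu .
\ee
Indeed $y^j|\partial_y^jZ_0|\le C\min(h^{1-\beta},hy^{-\beta})\le C\omega_\mu$, and the terms containing $x$-derivatives of $h$ contribute at most $Cr^{mq-1}y^{1-\beta}\le Cr^\kappa$. For $Z_1$, apply interior estimates, on a cylinder of radius $cy$ at a point $X'$, to $\mathcal E-d_ph(X')y^{-\beta}$. This function is annihilated by $\cL_0$ and is $O(r^\kappa L)$ there. This proves \eqref{DZ}.

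A direct computation gives
$$\cL_0Z=|\nabla y|^{-p}N(\xi_0)+\bigl(V'(y+h)-V'(y)\bigr)(h_t-\Delta_xh)-V''(y+h)|\nabla_xh|^2 .$$
The last two terms are $O(r^{2mq-2}y^{-1-\beta})$. With \eqref{DZ}, we deduce that
$$\cL Z=N(\xi_0)+O(y^{-2}\omega_{\mu+1}).$$

{\bf Step 3.} {\it Comparison of the sources.} Both $|\nabla w|$ and $|\xi_0|$ are at most $C\min(y^{-\beta},r^m/y)$. Consider a point with $y\le cr^{1+2q\delta}$, and let $\vfi$ be the value of $P$ there. By \eqref{layer}, $|u-V_\vfi|\le Cr^{m+\delta}$ on the ball of radius $cy$. By \eqref{whit}, we also have $y^{3/2}[\nabla(u-V_\vfi)]_{C^{1/2}}\le Cr^m$. Interpolation gives $y|\nabla w-\xi_0|\le Cr^{m+\delta/3}$, hence
$$y^2|N(\nabla w)-N(\xi_0)|\le C\omega_{\mu+\delta/3}.$$
For larger $y$, we use \eqref{N} with exponent $1$:
$$y^2\bigl(N(\nabla w)+N(\xi_0)\bigr)\le C\omega_\mu(r^my^{\beta-1})^{1-\sigma}\le C\omega_{\mu+1-\sigma_p}.$$
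Here $\sigma_p<1$, because $p>3$. So $y^2|\cL(w-Z)|\le C\omega_{\mu+4\delta_1}$, where $\delta_1>0$ does not depend on $\sigma$.

\smallskip
{\bf Step 4.} {\it Conclusion.} Let $\mu'=\kappa+2\delta_1$, reducing $\delta_1$ so that $(\kappa,\mu']$ contains no integer. Choose $\sigma$ such that $\mu>\kappa-\alpha\delta_1$. Proposition \ref{exp} gives \eqref{w2}, and the part of $\Phi$ of degree less than $\mu$ is the polynomial in \eqref{R}.

Now apply \eqref{tr} at $y=r^{1+\delta_1}$. Its right-hand side is $o(|\phi|+r^\kappa)$. Moreover $\omega_{\mu'}=o(r^\kappa)$ and $Z_0\le CP^qy^{-\beta}=o(P)$. Thus \eqref{phi2} follows from \eqref{w2} and \eqref{Z1}.
\end{proof}

\begin{proof}[Proof of the necessary condition in Theorem \ref{rule}(ii)]
Since $\phi>0$ for $t<0$, Propositions \ref{class} and \ref{second} give $\Phi+c_*LF_P\ge-o(P+r^\kappa L)$. By continuity, this also holds for $t=0$. Let $(x,\tau)\in\mathcal Z$. The functions $P$ and $F_P$ are even in $x$, whereas the term of degree $m+1$ of $\Phi$ is odd. We may thus assume that this term is nonpositive at $(x,\tau)$. A term of degree $m+2$ is present only if $p=p_m$, and is then $o(r^\kappa L)$. Evaluating at $(\lambda x,\lambda^2\tau)$ and letting $\lambda\to0$, we get $F_P(x,\tau)\ge0$.
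\end{proof}

\section{Proof of main results: construction of the solutions}

In Proposition \ref{steer} and Lemma \ref{quad}, we fix $\sigma$ so that $\delta_0:=2\sigma-\gamma<1$. The first result allows us to modify a single homogeneous term of the expansion.

\begin{prop}\label{steer}
Let $\bar u\in\cS$ satisfy $|\bar w|\le Cr^2$ and $\bar f=O(r^\infty)$. Let $\Pi$ be a homogeneous polynomial of degree $k\ge2$, possibly zero. There is $A$ such that, for all small $\ell$, some $u\in\cS$ satisfies
$$u=\bar u\ \hbox{ for }t\le-2\ell^2,\qquad f=0\ \hbox{ for }t\ge-\ell^2,$$
$$|u-\bar u|\le A\min(r^k,\ell^2),\qquad u-\bar u=-W_\Pi+O(\omega_{k+\delta_0}).$$
Moreover $f$ and the constant in \eqref{bern} are bounded independently of $\ell$.
\end{prop}

\begin{proof}
{\bf Step 1.} {\it The controls.} Let $\zeta(t)=\zeta_0(t/\ell^2)$ be smooth, equal to $0$ for $t\le-2\ell^2$ and to $1$ for $t\ge-\ell^2$. Let $\chi=\chi_0(x/\ell,y/\ell)$, where $0\le\chi_0\le1$ is smooth, compactly supported in $\{y>0\}$, and equal to $1$ on $\{|x|+y\le K,\ y\ge1/K\}$. For polynomials $H$ of degree at most $k$, set
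$$\|H\|=\ell^{-k}\sup_{Q_\ell}|H|,\qquad g_H=\zeta'\chi W_H .$$
Note that $|W_H|\le C\|H\|(r+\ell)^k$. Let $v_1$ solve $\cL v_1=g_H$, with $v_1=0$ for $t\le-2\ell^2$. Where $\chi\ne1$, we have $(y/\ell)^{2+\gamma}(1+r/\ell)^{-4}\le C/K$. Hence
$$|\cL(v_1-\zeta W_H)|\le C(K^{-1}+\ell)\|H\|\,\ell^{\gamma-4}(r+\ell)^{k+4}y^{-2-\gamma}.$$
Apply Proposition \ref{lin}(ii), and then Proposition \ref{exp} in $Q_\ell$ with $\mu=k+\delta_0$. For $K$ large and $\ell$ small, the polynomial associated with $v_1$ lies within $\|H\|/4$ of $H$. We fix such a $K$, and restrict $H$ to the ball $\|H\|\le2\|\Pi\|+1$. Then $|v_1|\le C\ell^k$.

Let $u_H\in\cS$ have the same initial datum as $\bar u$, and the source $f=(1-\zeta)\bar f+g_H$. We have $|f|\le Cr^{k-2}$ and $\int\|f_t\|_\infty dt\le C$, so \eqref{bern} holds uniformly. The function $v=u_H-\bar u$ satisfies $|v|\le C\ell^2$ and
$$\cL v=g_H-\zeta\bar f+\mathcal N,\qquad\mathcal N=N(\nabla w_H)-N(\nabla\bar w).$$
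Let $A\ge1$; the constants $C$ below do not depend on $A$. By \eqref{N} and \eqref{whit}, as long as
\be\label{boot}
|v|\le Ar^k,
\ee
we have $|\mathcal N|\le C_2A^2y^{-2}\omega_{k+\delta_0}$.

\smallskip
{\bf Step 2.} {\it Choice of $H$.} Let $\widetilde{\mathcal N}$ be $\mathcal N$ truncated at $\pm C_2A^2y^{-2}\omega_{k+\delta_0}$. Let $\tilde v$ solve $\cL\tilde v=g_H-\zeta\bar f+\widetilde{\mathcal N}$, with $\tilde v=0$ for $t\le-2\ell^2$. By Proposition \ref{lin}(ii),
$$|\tilde v-v_1|\le CA^2(r+\ell)^{k+\delta_0+\gamma}y^{-\gamma}.$$
So the polynomial $J(H)$ associated with $\tilde v$ in $Q_\ell$ satisfies
$$\|J(H)-H\|\le\tfrac14\|H\|+CA^2\ell^{\delta_0}.$$
The map $J$ is continuous. Indeed, $u_H$ depends continuously on $H$ in $C^1_{loc}$, and Propositions \ref{lin} and \ref{exp} provide uniform bounds and uniqueness. For $\ell$ small, Brouwer's theorem applied to $H\mapsto H-J(H)-\Pi$ gives $H$ with $J(H)=-\Pi$. For this $H$,
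\be\label{tv}
|\tilde v+W_\Pi|\le C\ell^{-\delta_0}\omega_{k+\delta_0}\ \hbox{ in }Q_\ell,\qquad|\tilde v|\le C\omega_k\ \hbox{ for }r\le r_1,
\ee
where $r_1>0$ depends on $A$ but not on $\ell$.

\smallskip
{\bf Step 3.} {\it The truncation is inactive.} Suppose that \eqref{boot} holds up to some time. Up to that time, $v=\tilde v$. Let $\theta>0$ be small. In $\{y\ge\theta r/2,\ r\le r_1\}$ we have $|v|\le C\theta^{-\gamma}r^k$. For smaller $y$, apply Lemma \ref{rel} to $u_H$ and $\bar u$, in both orders, with $s=r(X_0)$, $d=\theta s$ and $\eps=CAs^k$. We obtain
$$|v|\le C\bigl(\theta^{-\gamma}+A\theta^{1-\beta}\bigr)r^k\quad\hbox{for }r\le r_2(A,\theta).$$
Choose $\theta$, and then $A$, so that this is at most $\frac A2r^k$. For $r\ge r_2$, we have $|v|\le C\ell^2\le\frac A2r^k$ if $\ell$ is small. By continuity, \eqref{boot} holds up to $t=0$. Thus $v=\tilde v$, and \eqref{tv} completes the proof.
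\end{proof}

Next we turn a local singularity into a classical solution in the whole domain.

\begin{prop}\label{glob}
Let $u^1$ be exact, with $|w^1|\le Cr^2$ and $\phi^1\ge r^M$ near the origin, for some integer $M\ge2$. Then \eqref{VHJ} has a nonnegative classical solution which blows up only at $a$ and satisfies $\phi\sim\phi^1$ and \eqref{full}.
\end{prop}

\begin{proof}
{\bf Step 1.} {\it Cutting off.} Apply Corollary \ref{cor} with $\eps=\phi^1(X_0)$. It gives $V_{2\eps}\le u^1\le V_{\eps/2}$ in $Q_{\lambda s}(X_0)$, and $|w^1|\le Cy^\alpha$ on the axis for $y\ge\lambda s$. So $u^1\ge y$ near the origin, and $u^1/y$ is locally bounded there except at the origin itself. By \eqref{whit} and Schauder estimates, $u^1$ is classical up to the boundary on this set, with $\nabla u^1$ locally Lipschitz.

Let $\chi$ be a spatial cutoff, equal to $1$ near $a$, with small support. Then $\bar u=\chi u^1+(1-\chi)y\ge y$ belongs to $\cS$ on a short time interval, and $\bar f=0$ near $a$. Let $u$ be given by Proposition \ref{steer}, with $\Pi=0$ and $k=M+1$.

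\smallskip
{\bf Step 2.} {\it $u$ is classical.} Apply \eqref{read} to $u$ and to $u^1$, with $\eps=|\phi|+\phi^1$. This gives $|\phi-\phi^1|\le C\lambda\eps+Cr^{M+1}$. Hence $\phi\sim\phi^1$, uniformly in $\ell$. As in Step 1, $u$ is classical in $\{0<r\le4r_0\}$, with $r_0$ independent of $\ell$.

At distance at least $r_0$ from $a$, we have $\bar u\le By$ for some $B$. Let $a'\in\partial\Omega$ with $|a'-a|\ge2r_0$. For $K$ large,
$$z=2By-Ky^2+|\cdot-a'|^2$$
satisfies $\cP z\ge f$ in $\{|\cdot-a'|<r_0,\ y<B/2K\}$. Since $u\le\bar u+A\ell^2$, with $u=\bar u$ initially, Proposition \ref{visc}(ii) gives $u\le z$ for $\ell$ small. Similarly $u\ge y/2+Ky^2$ in $\{y<1/4K\}$, and $u\ge y-A\ell^2>0$ elsewhere. Thus $u\ge0$, and $u/y$ is bounded away from the origin. So $u$ is a classical solution of \eqref{VHJ} for $-\ell^2\le t<0$, and it blows up only at $a$.

\smallskip
{\bf Step 3.} {\it Proof of \eqref{full}.} Let $h=(\phi(X_0)/c_p)^q$, and consider points on the axis of $X_0$ tending to the origin. If $y/h\to\infty$, Corollary \ref{cor} and \eqref{whit} give $|\nabla w|\le C(\phi+y^\alpha)/y=o(y^{-\beta})$. If $y/h$ is bounded, rescale $u$ around $X_0$ by the length $h$, which is $o(\phi^{1/\alpha})$. By \eqref{trap}, the rescaled solutions converge to $V(y+1)-V(1)$ and are bounded by $Cy$. Their gradients are then locally bounded by \eqref{whit}, so the convergence is $C^1$ up to the boundary.
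\end{proof}

\begin{cor}\label{poly}
Let $\Phi$ be a polynomial with $cr^M\le\Phi\le Cr^m$ for small $r$ and $\tau\ge0$, where $m\ge2$ is an integer and $M<\bar\kappa_m$. Then some nonnegative classical solution blows up only at $a$ and satisfies $\phi\sim\Phi$.
\end{cor}

\begin{proof}
Choose $\mu\in(M,\bar\kappa_m)$ in \eqref{R}. Starting from $\bar u=V$, apply Proposition \ref{steer} successively for $k=m,m+1,\dots,\lfloor\mu\rfloor$. Each step leaves unchanged the terms of degree less than $k$ of the polynomial in \eqref{R}, and adds $\Pi$ to its term of degree $k$. We can thus make this polynomial agree with $\Phi$ up to degree $\mu$. Lemma \ref{trace} gives $\phi\sim\Phi$, and Proposition \ref{glob} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rule}(i) and of the sufficient condition in (ii)]
For (i), take $\Phi=P+r^{m+2}$. If $\mathcal Z=\emptyset$, use $M=m$. Otherwise use $M=m+2$, which is less than $\bar\kappa_m$ for $m\ge4$ and $p<p_m$.

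For (ii), the same procedure gives an exact solution with $\Phi=P$ in \eqref{w2}, because $Z$ does not depend on the solution. If $F_P>0$ on $\mathcal Z$, then $P+c_*LF_P\ge c(P+r^\kappa L)$ for small $r$. So \eqref{phi2} gives $\phi\sim P+c_*LF_P$, and Proposition \ref{glob} applies.
\end{proof}

For $m=2$ we have $\bar\kappa_2<4$, so degenerate quadratic profiles need a further argument. We use the fact that they are invariant under some translations.

\begin{lem}\label{quad}
Let $p<4$ and let $P$ be admissible of degree $2$. Then there is an exact $u$ with $|w|\le Cr^2$ and $\phi\sim P+r^4$.
\end{lem}

\begin{proof}
After a rotation, $P$ is a linear combination of $\tau,x_1^2,\dots,x_{n-1}^2$. Let $\pi$ be the projection which sets to zero those of the variables $\tau,x_i$ that are absent from $P$, and write $g^\sharp=g-g\circ\pi$. Since $a_{ij}=\delta_{ij}+O(|x|^2)$ on $\{y=0\}$, the recursion defining $W_P$ gives $W_P^\sharp=O(r^4)$.

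We consider exact solutions with $|w|\le Cr^2$ and leading term $P$. They exist by Proposition \ref{steer}. By Schauder estimates, $y|\nabla w|+y^2|D^2w|\le C\min(r^2,y^{1-\beta})$. Also $|\nabla_xa_{ij}|\le Cr$. Hence a translate $u_e=u(\cdot+e)$, where $e$ is a shift of $(x,t)$ of parabolic size at most $s$, satisfies
\be\label{res}
|\cP u_e|\le Cs^2y^{-2}\min(s^2,y^{1-\beta})\quad\hbox{for }r\le Cs .
\ee

{\bf Step 1.} We claim that if $|w^\sharp|\le Cr^k$, where $2\le k<4$ and $k+\delta_0\notin\mathbb N$, then
\be\label{sharp}
w^\sharp=-W_\Phi^\sharp+O(\omega_{k+\delta_0}),\qquad\Phi=P+\Phi_3+\Phi_4,
\ee
with $\Phi_j$ homogeneous of degree $j$.

Let $N=N(\nabla w)$, $e=X-\pi X$ and $s=r(X)$. Then $|u_e-u|\le Cs^k$ for $r\le Cs$. By \eqref{whit}, \eqref{res} and \eqref{N}, we get $y^2|N^\sharp|\le C\omega_{k+\delta_0}$.

Let $\cL^\flat$ be $\cL$ with coefficients evaluated at $(0,y)$. Using the barrier $y^{-\gamma}$, solve $\cL^\flat Z=N\circ\pi$ near the origin among functions with $Z=Z\circ\pi$. Proposition \ref{exp} applies to $\cL^\flat$, with $\mu=2+\delta_0$, and by uniqueness the resulting polynomial is $\pi$-invariant. After subtracting the associated function, we have $Z^\sharp=0$ and $Z=O(\omega_{2+\delta_0})$. Schauder estimates then give
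$$\cL Z=N\circ\pi+O(y^{-2}\omega_{4+\delta_0}).$$
Proposition \ref{exp}, applied to $w-Z$, yields \eqref{sharp}.

\smallskip
{\bf Step 2.} Fix a small $\eta>0$, and let $k'\le\min(k+\eta\sigma,4-\eta)$. We claim that if moreover $W_\Phi^\sharp=O(r^{k'})$, then $|w^\sharp|\le Cr^{k'}$.

For $y\ge r^{(2-\eta)q}$, this follows from \eqref{sharp}, since $\omega_{k+\delta_0}=r^{k+2\sigma}y^{-\gamma}\le r^{k+\eta\sigma}$. For smaller $y$, let $e=X_0-\pi X_0$, $s=r(X_0)$ and $d=s^{(2-\eta)q}$. Apply Lemma \ref{rel} at $\pi X_0$ with $\bar u=u_e$, and at $X_0$ with $\bar u=u_{-e}$. By \eqref{res}, we may take $\eps=C(s^k+s^{3-\beta})$. Then
$$\eps(d/s)^{1-\beta}\le C\bigl(s^{k+1+\beta-\eta}+s^{4-\eta}\bigr)\le Cs^{k'},$$
which proves the claim.

\smallskip
{\bf Step 3.} Starting from $k=2$, finitely many applications of Steps 1 and 2 give \eqref{sharp} with $k=3$. Apply Proposition \ref{steer} with $\Pi=-\Phi_3$. The new solution satisfies $|w^\sharp|\le Cr^3$, and $w^\sharp=o(r^3)$ for $y\ge r/2$. So its expansions \eqref{sharp} with $k\ge3$ have $W_\Phi^\sharp=O(r^4)$, and in particular $\Phi_3^\sharp=0$. We may therefore continue up to $k=4-\eta$. One more application of Proposition \ref{steer}, with $\Pi=(|x|^2+\tau)^2-\Phi_4$, gives a solution with
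\be\label{last}
w^\sharp=-W_\Phi^\sharp+O(\omega_{4-\eta+\delta_0}),\qquad\Phi^\sharp=\bigl((|x|^2+\tau)^2\bigr)^\sharp .
\ee

{\bf Step 4.} Let $r=r(X_0)$ and $y=r^{(2-2\eta/\sigma)q}$. At this height, the error in \eqref{last} is $O(r^{4+\eta})$. Since $q>3/2$, we have $r^2(y/r)^\alpha=o(r^4)$ if $\eta$ is small and $\alpha$ is close to $1$. So \eqref{tr} gives
$$w=-\phi+o(|\phi|+r^4)$$
at height $y$, on the axes of both $X_0$ and $\pi X_0$. (If $r(\pi X_0)<y$, then both $w$ and $\phi$ are $O(y^2)$ there.) Hence
$$\phi^\sharp=(r^4)^\sharp+o\bigl(|\phi|+|\phi\circ\pi|+r^4\bigr).$$
Finally $P=P\circ\pi\ge c(r\circ\pi)^2$, so Lemma \ref{trace} gives $\phi\circ\pi=(1+o(1))P$. Thus $\phi\sim P+r^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
If $m\ge4$, then $p<p_*\le p_m$ and Theorem \ref{rule}(i) applies. If $m=2$, use Lemma \ref{quad} and Proposition \ref{glob}, noting that $p_*<4$.
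\end{proof}

\section{Proof of main results: forbidden profiles and new rates}

Let $m\ge4$, $p\ge p_m$, and let $(x,\tau)\neq0$ be a zero of $P$. Using the expansion of $\cT_\theta P^q$ in the powers $\theta^{mq/2-j}$ at infinity, we define the finite part
$$I(z)={\rm f.p.}\int_0^\infty\theta^{-1-z}\,\cT_\theta P^q(x,\tau)\,d\theta,$$
which is meromorphic for ${\rm Re}\,z<1$. By \eqref{defF},
\be\label{FI}
F_P(x,\tau)=-I(\beta/2)\ \hbox{ if }p>p_m,\qquad F_P(x,\tau)=-{\rm Res}_{z=\beta/2}\,I\ \hbox{ if }p=p_m .
\ee
In each example, $I$ contains the factor $\Gamma(z-mq/2)$. Since $\kappa/2\in(m/2,m/2+1]$, its value, or its residue, at $z=\beta/2$ has the sign $(-1)^{m/2+1}$.

\begin{proof}[Proof of Theorem \ref{rule}(iii)]
We have $(i+j)(q-1)\le1+\beta/2$ and $q-1>\beta$. Hence $i<iq<i+1$ and $j<jq<j+1$. At $(x,\tau)=(0,1)$, we have $\cT_\theta P^q=c\,\theta^{jq}(1+\theta)^{iq}$, so that
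$$I(z)=c\,\frac{\Gamma(jq-z)\,\Gamma(z-mq/2)}{\Gamma(-iq)}.$$
Thus $F_P(0,1)$ has the sign $(-1)^{j+1}$.

At $|x|=1$, $\tau=0$, we have $\cT_\theta P^q=c\,\theta^{mq/2}\,{}_1F_1\bigl(-jq;\frac{n-1}2;-\frac1{4\theta}\bigr)$. The classical Mellin transform of Kummer's function gives
$$I(z)=c\,4^z\,\frac{\Gamma(iq-z)\,\Gamma(z-mq/2)}{\Gamma(-jq)\,\Gamma\bigl(\frac{n-1+mq}2-z\bigr)}.$$
Thus $F_P(x,0)$ has the sign $(-1)^{i+1}$. These points exhaust $\mathcal Z$, and Theorem \ref{rule}(ii) concludes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $P=(x_1^2-b\tau)^2$ and consider its zero $x_1=\sqrt b$, $\tau=1$. Let $g$ be a standard Gaussian variable, and set $A=2\sqrt{2b}\,g$ and $B=2g^2-b$. Then $\cT_\theta P^q=\psi_{2q}(\theta)$, where
$$\psi_\lambda(\theta)=\mathbb E\,|A\sqrt\theta+B\theta|^\lambda=e^{\theta\Delta}\bigl[|x_1^2-b(1+\theta)|^\lambda\bigr](\sqrt b).$$
This function is holomorphic for ${\rm Re}\,\lambda>-1$. It is $O(\theta^{{\rm Re}\,\lambda/2})$ as $\theta\to0$, and $\theta^{-\lambda}\psi_\lambda$ is a smooth function of $1/\theta$ at infinity. So $I(\lambda,z)={\rm f.p.}\int_0^\infty\theta^{-1-z}\psi_\lambda\,d\theta$ is meromorphic in the convex set $\{{\rm Re}\,\lambda>-1,\ {\rm Re}\,z<{\rm Re}\,\lambda/2\}$.

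For $\lambda<z<\lambda/2$ with $|\lambda|$ small, the integral converges absolutely. Fubini's theorem and the symmetry $g\to-g$ then give $I=I_1I_2$, where
$$I_1=\int_\R|v|^{\lambda-2z-1}|1+v|^\lambda dv
=\sqrt\pi\,\frac{\Gamma(\frac\lambda2-z)\,\Gamma(\frac{\lambda+1}2)\,\Gamma(z-\lambda)}{\Gamma(\frac{1-\lambda}2+z)\,\Gamma(-\frac\lambda2)\,\Gamma(\frac12+\lambda-z)},\qquad
I_2=\mathbb E\bigl[|A|^{2\lambda-2z}|B|^{2z-\lambda}\bigr].$$
(The first integral is a sum of three beta integrals.) We continue this identity to $(\lambda,z)=(2q,\beta/2)$.

For $p\ge p_*$ we have $1<q<2$ and $2<2q-\beta<3$. Hence $\Gamma(-q)>0$ and $\Gamma(\frac{1-2q+\beta}2)<0$, and the value, or residue, of $\Gamma(z-2q)$ is negative. So the value, or residue, of $I_1$ is positive.

Since $\beta-2q$ is not an integer, $I_2$ is regular at this point. It equals $(8b)^{\kappa/2}$ times the finite part of $\mathbb E[|g|^\kappa|2g^2-b|^{\beta-2q}]$. The region $|g|\le\sqrt b/2$ contributes at least $cb^{\beta-2q}$ to this expectation. The rest, which contains the singularities, contributes $O(b^Ce^{-b/8})$. So $I_2>0$ for $b$ large.

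By \eqref{FI}, $F_P<0$ at this zero. By Theorem \ref{rule}(ii), $P$ is not a profile.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rates}]
By \eqref{full}, $\|\nabla u(t)\|_\infty\sim((p-2)\min_x\phi)^{-1/(p-2)}$, where the minimum is taken near $x=0$.

For (i) and (ii), take $P=\tau|x|^2$. We have seen that $F_P>0$ on $\mathcal Z$, so there is a solution with $\phi\sim P+c_*LF_P$. Since $F_P$ is radial in $x$, we get $\phi\sim c|x|^\kappa L$ at $\tau=0$. For $|x|\ge\eps\sqrt\tau$, we have $\phi\ge c\eps^2\tau^2$. Hence the minimum of $\phi$ is attained where $|x|=o(\sqrt\tau)$, and it is equivalent to $c_*F_P(0,1)\tau^{\kappa/2}L$.

For (iii), write $\vartheta=i/l$ with integers $1\le i<l$, and set
$$\Phi=\bigl(|x|^{2l}-\tau^{l+1}\bigr)^2r^{2j-4l-4}+|x|^{2i}r^{2j-2i},\qquad m=2j-4.$$
If $|x|^2\le(1-\eps)\tau^{1+1/l}$, the first term is at least $c_\eps r^{2j}$. Otherwise the second term is at least $cr^{2j+2\vartheta}$, and also at least $(1-\eps)^i\tau^{j+\vartheta}$. On the set $|x|^2=\tau^{1+1/l}$ we have $\Phi\sim\tau^{j+\vartheta}$. Therefore
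$$cr^{m+6}\le\Phi\le Cr^m,\qquad\min_x\Phi\sim\tau^{j+\vartheta}.$$
For $j$ large, $m+6<\bar\kappa_m$, and Corollary \ref{poly} applies.
\end{proof}

\section{A heuristic explanation of the critical exponents}

The following formal argument is not used in the proofs. In the quasi-stationary approximation of \cite{PS1}, $u\approx V(y+h)-V(h)$ with $V(h)=\phi$. Just outside the layer, this reads
$$w\approx d_phy^{-\beta}-\phi .$$
There $\cL_0w\approx0$, so $y^\beta w$ solves the extension problem for $(\partial_t-\Delta_x)^{\beta/2}$. Its Dirichlet value is $d_ph$, and its Neumann value is proportional to $\phi$. This suggests the effective law
$$\phi\approx\Phi+c\,(\partial_t-\Delta_x)^{\beta/2}\phi^q,\qquad c>0,$$
where the smooth function $\Phi$ records the influence of the rest of the domain.

If $\phi\approx P$, the nonlocal term has order $mq-\beta$. On the zero set of $P$, the first smooth term which can keep $\phi$ positive has order $m+2$, since the term of order $m+1$ is odd. If $mq-\beta>m+2$, that smooth term dominates and can be chosen freely, so every profile occurs. Otherwise the layer itself decides the sign of $\phi$. A negative sign means that the boundary condition is lost at nearby points, so the singularity cannot be reached by a classical solution. The equality $mq-\beta=m+2$ is the equation for $p_m$.

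\end{document}
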